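\documentclass[10pt]{amsart}
\usepackage{latexsym, amsmath, amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cd}{\,\cdot\,}
\newcommand{\R}{{\mathbb R}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\ext}{{\R^3\backslash\K}}
\newcommand{\bdy}{{\partial\K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{{\mathcal T}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\pf}[1]{\noindent{\em Proof of #1:} }

\begin{document}

\title[Quasilinear waves in exterior domains]
{Quasilinear waves in exterior domains:\\ Blow up with a null structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth obstacle in $\R^3$, diffeomorphic to a ball, outside of which the equation
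$\partial_t(u_t+u_t^p)=\Delta u$ has arbitrarily small, compactly supported data whose solutions blow up.
The same obstacle works for every odd $p\ge3$. These equations conserve a positive energy and satisfy
the null condition, and their small solutions are global outside of any nontrapping obstacle. The
lifespan in our examples exceeds that of the local theory by at most an arbitrarily small power of the
size of the data.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we shall show that the shape of an obstacle can force small solutions of a quasilinear
wave equation to blow up. Our equations are scalar and Lagrangian, they have a positive conserved
energy, and their nonlinearities may vanish to as high an order as one likes. The obstacle is compact
and smooth, its exterior is connected, and it does not depend on the size of the data.

Without a boundary, the null condition yields global small solutions for wave equations \cite{Ch, K}
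and for isotropic elasticity \cite{Agemi, Si}. These theorems were carried over to star-shaped and
nontrapping obstacles in \cite{ST, KSS1, MT}. Trapped rays were first permitted in \cite{MS1, MNS1},
which cover the unions of convex bodies from \cite{I1, I2}. All of these arguments rest on a rapid decay
of local energy, and Metcalfe and Thomases \cite{MT} point out that this is all that their proof asks of
the geometry. For a general obstacle, however, the local energy is only known to decay logarithmically
\cite{Burq}, and no more is true when rays are stably trapped. One would like to know whether the
geometric hypothesis belongs to the problem or only to the method.

The same question has been raised in general relativity, where Keir \cite{Keir} proposed that stable
trapping leads to nonlinear instability and perhaps to singularities. See \cite{BCPS} for a numerical
study. The closest result to ours is that of Kehle and Moschidis \cite{KM}. For a cubic, energy
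conserving, quasilinear wave equation on generic Schwarzschild--AdS backgrounds, they find solutions
whose $H^s$ norm is initially arbitrarily small and later arbitrarily large. We go from the growth of
norms to the breakdown of the solution, in a flat exterior domain.

Our solutions consist of two waves. The first is a standing wave which is held between two nearly
parallel mirrors by a shallow dimple, much like a bound state in a bulged waveguide \cite{BGRS}. It makes
the wave speed oscillate in step with a ray that bounces between the mirrors. The second is a far
smaller pulse which follows this ray. The pulse is compressed a little on each trip, and it eventually
steepens according to Burgers' equation. We control the exact solution until the front is very steep,
and we then show that it cannot stay smooth, since the front would have to outrun the characteristics
ahead of it.

Several of the ingredients are borrowed. Exponential compression of linear waves by periodic walls or
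coefficients is well known \cite{Cooper, LP, CR}. A related transport mechanism produces growth of
Sobolev norms for a one-dimensional quasilinear equation in \cite{MM}. Recent breakdown results for small
perturbations of an imploding flow and for a one-dimensional Euler--Poisson system are found in
\cite{CRS} and \cite{EP}. The pulse is built by weakly nonlinear geometric optics \cite{HK}, and its
error is compared to a growth bound for the linearized flow in the manner of \cite{Grenier}. The last
step descends from the averaging arguments of \cite{J, Si2}, combined with the relative energy of
\cite{Daf}.

We now state the problem and the result. For an odd integer $p\ge3$, we consider
\begin{equation}\label{main.equation}
\begin{cases}
\partial_t\bigl(\partial_tu+(\partial_tu)^p\bigr)=\Delta u,\quad (t,x)\in\R_+\times\ext,\\
u|_\bdy=0,\\
u(0,\cd)=f,\quad\partial_tu(0,\cd)=g.
\end{cases}
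\end{equation}
The equation is hyperbolic whatever the size of $u$, and it conserves
$$\int\Bigl(\frac12u_t^2+\frac p{p+1}u_t^{p+1}+\frac12|\nabla u|^2\Bigr)\,dx.$$
For $p=3$, it is the scalar model of a Kerr medium.\footnote{Shocks arising from large, short pulse
data in $\R^3$ are studied in \cite{MY}.} Since there are no quadratic terms, the null condition holds,
and small solutions are global for the obstacles of \cite{ST, MS1, MNS1}.

Smooth data are called {\em compatible} if all of the functions $\partial_t^ju(0,\cd)$, computed formally
from the equation, vanish on $\bdy$. The {\em lifespan} $T_*(f,g)$ is the supremum of the $T$ for which
\eqref{main.equation} has a solution on $[0,T]$ that is smooth up to the boundary. No smallness is asked
of this solution.

Write $x=(y,z)\in\R^2\times\R$. We say that a compact, smooth obstacle $\K_0$ with connected exterior
{\em has a gap} if, for some open disc $D\subset\R^2$ and some $c_0>0$,
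$$(\R^3\backslash\K_0)\cap\bigl(D\times(-c_0,\pi+c_0)\bigr)=D\times(0,\pi).$$
The width $\pi$ is only a normalization. A horseshoe with flat, facing ends is an example that is
diffeomorphic to a ball.

\begin{theorem}\label{main.theorem}
Let $\K_0$ have a gap. Then every $C^\infty$ neighborhood of $\K_0$ contains a smooth obstacle $\K$ with
the following property. For each odd $p\ge3$, there are smooth, compatible data $(f_n,g_n)$ which vanish
outside of a fixed ball and tend to zero in $C^\infty$, and for which \eqref{main.equation} has no global
smooth solution. Moreover, for any $N\ge1$ and $\eta>0$,
\begin{equation}\label{lifespan}
T_*(f_n,g_n)\le\bigl(\|f_n\|_{H^N}+\|g_n\|_{H^{N-1}}\bigr)^{-(p-1)-\eta}
\end{equation}
when $n$ is sufficiently large.
\end{theorem}

For large $N$, the energy method gives a lifespan of at least $c\eps^{-(p-1)}$ for data of size $\eps$
outside of any obstacle. Thus, the exponent in \eqref{lifespan} is optimal up to $\eta$, and outside of
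$\K$ dispersion gains essentially nothing for these data.

Let us also say what is not proved. The obstacle is specially constructed, and we do not claim that
every stably trapped ray causes blow up. We do not treat the Lam\'e system. Finally, we follow the
solution, with $\partial_tu$ uniformly small, to within one unit of time of $T_*$, but we do not describe
the first singularity.

The article is arranged in the following way. After fixing notation, we construct the standing wave and
study its rays in Section \ref{standing}. The pulse and the data are constructed in Section \ref{pulse}.
Section \ref{energy} contains the energy estimates which keep the exact solution near the approximate
one. Theorem \ref{main.theorem} is proved in Section \ref{blowup}.

\subsection{Notation}
We set $q=p-1$ and $F(\psi)=\psi+\psi^p$, and we work mostly with $\psi=\partial_tu$, which solves
\begin{equation}\label{psi.equation}
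\partial_t^2F(\psi)=\Delta\psi,\qquad\psi|_\bdy=0,
\end{equation}
with $\psi(0)=g$ and $F'(g)\partial_t\psi(0)=\Delta f$. Conversely, such a $\psi$ yields the solution
$u=f+\int_0^t\psi$ of \eqref{main.equation}. Space-time derivatives of order $n$ are denoted $\partial^n$.

Fix a closed disc $D_0\subset D$. If $d-\pi$ is smooth, is supported in $D_0$, and has $C^{10}$ norm at
most $c_0/2$, let $\K_d$ be the obstacle that is obtained by moving the upper mirror to $z=d(y)$. The
constants in the Sobolev and elliptic estimates that we use are uniform over these obstacles.

Until the end of the proof, we fix $p$, an integer $J\ge10$, and an open disc $D'\subset D_0$, whose
center we take as the origin. All of the approximate solutions will be supported over $D'$, so the values
of $d$ elsewhere play no role. We put $L=6000J$. We then choose a large $K$, then a large $M$, and
finally let an integer $k$ tend to infinity. We set
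\begin{equation}\label{parameters}
\eps=k^{-J},\quad r=k^{-1/J},\quad\delta=(kr)^{-1},\quad\omega=k\sqrt{1-\delta^2},\quad h_0=k^{-K}.
\end{equation}
The symbols $\lesssim$, $\approx$, $O$, and $o$ refer to $k\to\infty$ with everything else fixed. We write
$A\lessapprox B$ if $A\le k^CB$ for large $k$, where $C$ is {\em independent of $K$ and $M$}. Exponents
called $C$ always have this property. Such losses are beaten by any fixed positive power of $h_0$ once
$K$ is large. A function is {\em tame} if it and each of its derivatives are $\lessapprox1$ in absolute
value.

\bigskip
\section{Standing waves and trapped rays}\label{standing}

The delay that a ray suffers on crossing the standing wave will be given by
$$G(\theta)=\int_0^\pi\cos^q(\theta+z)\sin^qz\,dz.$$
Let $G_*=\max|G'|$. Since $G$ is even and $\pi$-periodic, we may fix $\theta_*$ with
$G'(\theta_*)=-G_*$ and $\sin\theta_*<0$. We put $\alpha_0=pG(\theta_*)/\pi$. In Section \ref{energy}, it
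will be essential that $G_*>3/4$.

\begin{lemma}\label{lemma.G}
For every even $q\ge2$, we have $G_*\ge0.757$.
\end{lemma}

\pf{Lemma \ref{lemma.G}}
With $\nu=\sin^2(\theta/2+\pi/4)$, we have $G=\int_{-\pi/2}^{\pi/2}(\cos^2t-\nu)^q\,dt$. Hence,
$$G_*\ge q\sqrt{\nu(1-\nu)}\int_{-\pi/2}^{\pi/2}(\cos^2t-\nu)^{q-1}\,dt,\qquad0\le\nu\le1.$$
For $q=2$, the maximum of the right side is $\pi/4$. For $q\ge4$, take $\nu=1/(2q)$. The set where
$\cos^2t<\nu$ has length at most $\pi\sqrt\nu$, and so it contributes at least
$-\frac\pi2\nu^{q-1}\ge-\pi/1024$. On the rest, substitute $\sin t=\sqrt{1-\nu}\,x$. The contribution is at
least
$$\sqrt{\frac q2}\,(1-\nu)^q\int_{-1}^1(1-x^2)^{q-1}\Bigl(1+\frac{1-\nu}2x^2\Bigr)dx
\ge\sqrt{\frac\pi2}\,(1-\nu)^q\Bigl(1+\frac{1-\nu}{4q+2}\Bigr),$$
since $\Gamma(q+\frac12)\le\sqrt q\,\Gamma(q)$. Now $(1-\nu)^q\ge e^{-1/2}(1-\frac1{7q})$ and
$\frac{1-\nu}{4q+2}\ge\frac1{6q}$. Thus, $G_*\ge\sqrt{\pi/(2e)}-\pi/1024>0.757$.\qed

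\subsection{The standing wave}
We choose the transverse profile of the wave first and let it dictate the shape of the dimple.

\begin{lemma}\label{lemma.A}
There is a smooth radial function $0<A\le1$ on $\R^2$, equal to $1$ for $|Y|\le1$ and to the Bessel
function $K_0(|Y|)$ for $|Y|\ge4$, such that
$$P_n=\Delta-n^2U,\qquad U=\Delta A/A,$$
is invertible on radial Schwartz functions for every integer $n\ge2$. The range of $P_1$ consists of the
radial Schwartz functions that are orthogonal to $A$.
\end{lemma}

\pf{Lemma \ref{lemma.A}}
Since $U=1$ for $|Y|\ge4$, the operator $P_n$ is self-adjoint and Fredholm, and $L^2$ solutions of
$P_nB\in\mathcal S$ lie in $\mathcal S$. The radial kernel of $P_1$ is spanned by $A$. We must exclude a
radial kernel for $n\ge2$.

Start with a profile $A$ that equals $K_0$ for $|Y|\ge2$, and consider $A+\eta\varphi$ for small $\eta$,
where $\varphi\ge0$ is a nonzero radial bump in $3<|Y|<4$. There is a kernel exactly when the regular
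radial solution $B$ of $P_nB=0$ has vanishing Wronskian with $K_0(n|Y|)$ at $|Y|=5$. This Wronskian is
analytic in $\eta$. If it vanishes at $\eta=0$, then by Green's formula its derivative there is a nonzero
multiple of
$$\int\partial_\eta U\,B^2=\int\varphi\,(\Delta-1)\frac{B^2}A
=2\int\varphi\Bigl(A\Bigl|\nabla\frac BA\Bigr|^2+(n^2-1)\frac{B^2}A\Bigr)>0.$$
Thus, only countably many $\eta$ need to be avoided.\qed

Over $D'$, we use the variables $\tau=\omega t$, $Y=y/r$, and $Z=\pi z/d(y)$.

\begin{proposition}\label{prop.standing}
For $|\alpha|\le1$ and large $k$, there are smooth functions $d(y)$ and $\psi_0(t,y,z)$, radial in $y$ and
depending continuously on $\alpha$ in $C^\infty$, with the following properties. The function $d-\pi$ is
tame and supported in $|y|\le4r$, $\|d-\pi\|_{C^J}\le k^{-1/2}$, and
\begin{equation}\label{d.center}
d(y)=\pi\bigl(1-\delta^2+\eps^q(\alpha_0+\alpha|Y|^2)\bigr)^{-1/2},\qquad|Y|\le1.
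\end{equation}
The function $\psi_0$ is even and $2\pi$-periodic in $\tau$, is supported over $D'$, and vanishes on both
mirrors. It satisfies
\begin{equation}\label{psi0}
\psi_0=\eps\bigl(A(Y)\sin kZ\cos\tau+O(k^{-1/2})\bigr),
\end{equation}
where the error bound is stable under $\partial_\tau$, $\partial_Y$, and $k^{-1}\partial_Z$, and
\begin{equation}\label{R0}
\bigl|\partial^n\bigl(\partial_t^2F(\psi_0)-\Delta\psi_0\bigr)\bigr|\lesssim k^{n-M},\qquad n\ge0.
\end{equation}
\end{proposition}

\pf{Proposition \ref{prop.standing}}
Fix radial $W_1,W_2\in C_c^\infty(\{|Y|<4\})$, with $W_1=1$ and $W_2=0$ for $|Y|\le1$, and with
$0\le W_2\not\equiv0$. For a constant $c$ that is to be found, let
$$d=\pi(1+\delta^2W)^{-1/2},\qquad W=U-1+\eps^q\delta^{-2}(\alpha_0+\alpha|Y|^2)W_1+cW_2.$$
If $c=O(1)$, the claims about $d$ hold, as $\delta^2r^{-J}=k^{-1+2/J}$. For $\psi_0=\eps\Psi$, the quantity
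$\eps^{-1}r^2(\Delta\psi_0-\partial_t^2F(\psi_0))$ equals
\begin{multline*}
\mathcal R(\Psi,c)=r^2(\partial_Z^2-k^2\partial_\tau^2)\Psi+\partial_\tau^2\Psi+Wk^{-2}\partial_Z^2\Psi\\
+\Bigl(\nabla_Y+\frac{\delta^2\nabla W}{2(1+\delta^2W)}Z\partial_Z\Bigr)^2\Psi
-r^2\omega^2\eps^q\partial_\tau^2(\Psi^p).
\end{multline*}
We work with finite sums $\sum_{n\text{ odd}}\Psi_n(Y,Z)\cos n\tau$ that are radial in $Y$. In this proof,
$O(\cdot)$ is understood to be stable under $\partial_Y$, $k^{-1}\partial_Z$, and multiplication by $Y$. Let
$$\mathcal L=r^2(\partial_Z^2-k^2\partial_\tau^2)+\partial_\tau^2+(U-1)k^{-2}\partial_Z^2+\Delta_Y.$$
This operator acts on $B(Y)\sin nkZ\cos n\tau$ as $P_n$ acts on $B$. In particular, it annihilates
$\Psi^0=A\sin kZ\cos\tau$. Since $k\delta^2+\eps^q\delta^{-2}=O(k^{-1/2})$, we have
$\mathcal R(\Psi^0,0)=O(k^{-1/2})$.

Given $E=O(1)$, we claim that there are $\dot\Psi,\dot c=O(1)$, with $\dot\Psi=0$ at $Z=0,\pi$, for which
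\begin{equation}\label{parametrix}
\mathcal L\dot\Psi-\dot c\,W_2\Psi^0=E+O(k^{-1/2}).
\end{equation}
Write $E_n=E_n'(Y)\sin nkZ+E_n''$, with $E_n''$ orthogonal to $\sin nkZ$ in $L^2(0,\pi)$. By Lemma
\ref{lemma.A}, we can solve $P_nB_n=E_n'$ for $n\ge3$, and $P_1B_1-\dot c\,W_2A=E_1'$ with $B_1\perp A$. Set
$$\dot\Psi_n=B_n\sin nkZ+\frac1{nkr^2}\int_0^Z\sin\bigl(nk(Z-Z')\bigr)E_n''(Y,Z')\,dZ'.$$
The last term vanishes at $Z=0,\pi$. It is $O(k^{-1/2})$, and $r^2(\partial_Z^2+n^2k^2)$ maps it to $E_n''$.
This gives \eqref{parametrix}.

If $\Psi-\Psi^0,\,c=O(k^{-1/2})$ and $\dot\Psi,\dot c=O(k^{-j/2})$ with $j\ge1$, then
$$\mathcal R(\Psi+\dot\Psi,c+\dot c)=\mathcal R(\Psi,c)+\mathcal L\dot\Psi-\dot c\,W_2\Psi^0+O(k^{-(j+1)/2}).$$
Each use of \eqref{parametrix} therefore gains $k^{-1/2}$, and after $2M$ steps $\mathcal R=O(k^{-M})$. We
finish by multiplying by a fixed radial cutoff in $C_c^\infty(D')$ that equals $1$ near $y=0$. By the rapid
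decay in $Y$, this costs $O(k^{-\infty})$.\qed

\subsection{A compressing ray}
Let $a=F'(\psi_0)=1+p\psi_0^q$, and note that $a=1$ on the mirrors. The characteristics of the eikonal
equation
\begin{equation}\label{eikonal}
|\nabla\Theta|^2=a(\Theta(x),x),
\end{equation}
parametrized by $t=\Theta$, are given by
\begin{equation}\label{rays}
\dot x=P/a,\qquad\dot P=(\nabla a+a_tP)/(2a),\qquad|P|^2=a.
\end{equation}
We continue them by specular reflection. A ray that leaves the lower mirror is described by $(t,y,\eta)$,
where $\eta=(P_1,P_2)$. Let $\mathcal P$ be the map that returns it to the lower mirror and then subtracts
$T_0=2\pi k/\omega=2\pi+o(1)$ from $t$. Note that $T_0$ is a period of $\psi_0$.

\begin{lemma}\label{lemma.ray}
For a suitable $\alpha\in(-1,1)$, the map $\mathcal P$ has a fixed point $(t_*,0,0)$ with $t_*=-3/2+o(1)$
and $\omega t_*=\theta_*+o(1)$ modulo $2\pi$. Its derivative there is
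$e^{-\kappa T_0}\oplus\mathsf M\oplus\mathsf M$, where
\begin{equation}\label{kappa}
\kappa=\frac{pG_*}{2\pi}k\eps^q(1+o(1)).
\end{equation}
The matrix $\mathsf M$ acts on each pair $(y_j,\eta_j)$, fixes a vector $(1,\eta_*)$ with $\eta_*=o(1)$, and
satisfies $\|\mathsf M^n\|\lesssim n+1$.
\end{lemma}

\pf{Lemma \ref{lemma.ray}}
By symmetry, the set $y=\eta=0$ is invariant and the derivative along it has the stated block form. An
axial ray satisfies $dt=\sqrt a\,|dz|$. By \eqref{d.center} and \eqref{psi0}, the map $\mathcal P$ acts on
$\theta=\omega t$ by
$$\theta\mapsto\theta+k\eps^q\bigl(pG(\theta)-\pi\alpha_0+o(1)\bigr).$$
The derivative of this map is
\begin{equation}\label{multiplier}
\exp\int\frac{a_t}{2a}\,dt=1+k\eps^q\bigl(pG'(\theta)+o(1)\bigr),
\end{equation}
where the integral is over one round trip. Hence, there is a unique fixed point near $\theta_*$. It
depends continuously on $\alpha$, and \eqref{kappa} holds. We locate $t_*$ by adding a multiple of
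$2\pi/\omega$.

Let $\mu=\eps^qr^{-2}$. Since $A$ is constant near the origin, \eqref{psi0} gives $\partial_{y_1}^2a=o(\mu)$
on the axis. Also, $a_t=o(1)$. The transverse linearization of \eqref{rays} is
$$\dot y_1=\eta_1/a,\qquad\dot\eta_1=(y_1\partial_{y_1}^2a+a_t\eta_1)/(2a).$$
At the upper mirror, $\eta_1$ jumps by $2y_1\partial_1^2d(0)=-(2\pi+o(1))\alpha\mu y_1$. Thus,
$$\mathsf M=\begin{bmatrix}1+O(\mu)&2\pi+o(1)\\-2\pi\alpha\mu+o(\mu)&1+o(1)\end{bmatrix},\qquad
\det\mathsf M=e^{-\kappa T_0}.$$
It follows that $\det(\mathsf M-I)=4\pi^2\alpha\mu+o(\mu)$, uniformly in $\alpha$, and so this determinant
vanishes for some $\alpha\in(-1,1)$. The eigenvalues of $\mathsf M$ are then $1$ and $e^{-\kappa T_0}<1$, which
bounds its powers. Its first row shows that $\eta_*=O(\mu)$.\qed

We fix this $\alpha$. It allows a thin bundle of rays to be compressed along the axis while it neither
spreads nor focuses. Let $x(\sigma,\xi)$ be the position at time $\sigma$ of the ray that leaves the lower
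mirror with
\begin{equation}\label{strip}
(t,y,\eta)=\bigl(t_*+\tfrac12\eta_*|\xi|^2,\ \xi,\ \eta_*\xi\bigr),
\end{equation}
and let
$$\Sigma=\{(\sigma,x(\sigma,\xi))\,:\,-1\le\sigma\le\kappa^{-2},\ |\xi|\le10\rho\}.$$
The reflections cut $\Sigma$ into sheets $\Sigma_0,\Sigma_1,\dots$, and the even sheets move upward. A
function on $\Sigma$ is called tame if it is tame on each sheet, uniformly over the sheets.

\begin{proposition}\label{prop.front}
Let $\rho=k^{-C}$ with $C$ sufficiently large. Then each sheet is a graph $t=\Theta(x)$ over a tube that
joins the mirrors. The change of variables between $x$ and $(\sigma,\xi)$ is tame in both directions, and
its derivative is within $o(1)$ of an isometry. The function $\Theta$ solves \eqref{eikonal}, and
$|\Delta\Theta|\le1/\rho$. Let
$$\T=2\nabla\Theta\cdot\nabla+\Delta\Theta=2a\partial_\sigma+\Delta\Theta,$$
and let $b$ and $h$ be the continuous solutions on $\Sigma$ of
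\begin{equation}\label{transport}
\T b=0,\qquad2\nabla\Theta\cdot\nabla h=a_th,\qquad(b,h)|_{\sigma=0}=(1,h_0).
\end{equation}
Then $\log b$ and $\log(h/h_0)$ are tame, and on $\Sigma_i$,
\begin{equation}\label{front.values}
\begin{gathered}
b=1+o(1),\qquad h=h_0e^{-\kappa\sigma}(1+o(1)),\\
(-1)^i\psi_0=\tfrac\eps2\bigl(\sin(2\omega\sigma-\theta_*)-\sin\theta_*+o(1)\bigr).
\end{gathered}
\end{equation}
\end{proposition}

\pf{Proposition \ref{prop.front}}
The vector field in \eqref{rays} is tame and has bounded first derivatives, and the reflections are
nearly normal. Thus, $\mathcal P$ is tame on a ball of radius $k^{-C}$ about the fixed point. We need at most
$\kappa^{-2}\lessapprox1$ iterates, and the corresponding powers of the linearization are $O(\kappa^{-2})$.
By Duhamel's formula and induction, the orbits of \eqref{strip} stay within $O(\kappa^{-2}\rho)$ of the fixed
point, and products of consecutive derivatives of $\mathcal P$ along them differ from those powers by
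$O(k^C\rho)$. Each higher derivative of an orbit solves the same linear recursion, with a source that is
built from lower derivatives. Hence, the orbits and the reflection times are tame in $\xi$. The exponents
here do not increase when $\rho$ is decreased.

Since $\mathsf M$ fixes $(1,\eta_*)$, we find that $\partial_\xi x=(I,0)+o(1)$ and
$\partial_\sigma x=(0,\pm1)+o(1)$. This gives the claims about the change of variables. The data
\eqref{strip} satisfy $dt=P\cdot dx$. This relation is preserved by the flow and by reflection, so
$\nabla\Theta=P$, which is \eqref{eikonal}.

The logarithms of $b$ and $h/h_0$ are integrals of tame functions along the rays, and so they are tame.
After decreasing $\rho$, it is therefore enough to check \eqref{front.values} at $\xi=0$. There,
$b^2|\partial_z\Theta|\det\partial_\xi y$ is constant, and $e^{\kappa\sigma}h$ is $T_0$-periodic by
\eqref{multiplier}. Finally, $(-1)^i\sin kZ=\sin(\omega\sigma-\theta_*)+o(1)$ during the first round trip, and
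hence always.\qed

\bigskip
\section{Pulses and residual estimates}\label{pulse}

\subsection{The profile equation}
Over the sheet $\Sigma_i$, we look for a pulse of the form
\begin{equation}\label{ansatz}
v_i=\frac\beta h\,m(x,X),\qquad X=\frac{t-\Theta(x)}{h(x)},
\end{equation}
where $\beta$ is a constant. We shall take $v=\sum_i(-1)^iv_i$. If $m$ is continuous on $\Sigma$, then $v$
vanishes on the mirrors. As $F$ is odd, the background for $v_i$ is $\hat\psi_0=(-1)^i\psi_0$.

We first choose $\beta$ and a stopping time $T$. The $\pi$-periodic function
$$\gamma_0(\tau)=\frac{pq}{2^q}\bigl(\sin(2\tau-\theta_*)-\sin\theta_*\bigr)^{q-1}$$
has mean $\bar\gamma>0$, because $q-1$ is odd and $\sin\theta_*<0$. Let $\tau_*$ maximize a primitive of
$\gamma_0-\bar\gamma$. Then
\begin{equation}\label{ladder}
\gamma_0(\tau_*)=\bar\gamma,\qquad\int_\tau^{\tau_*}(\gamma_0-\bar\gamma)\ge0\quad\text{for }\tau\le\tau_*.
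\end{equation}
Pick $T=\kappa^{-1}(L-1)K\log k+O(1)$ so that $\omega T=\tau_*$ modulo $\pi$ and so that $x_*=x(T,0)$ belongs
to an even sheet and has $1<z<2$. For large $k$, we have $T+1\le k^{qJ}\le\kappa^{-2}$. Set
\begin{equation}\label{scales}
H(t)=h_0e^{-\kappa t},\qquad h_*=H(T)\approx h_0^L,\qquad\beta=\kappa\eps^{1-q}h_*^2,\qquad\lambda=\kappa\rho^2.
\end{equation}

In the rest of this section, $\sigma\le T$, and so $\beta/h^2$ is tame. We write $\OO(w)$ for $w$ times a tame
function of $(\sigma,\xi,X)$ that is supported in $|\xi|\le\rho$, $0\le X\le X_0$. The constant $X_0$ will
depend only on $L$. Since $h$ is essentially decreasing, $\int_\sigma^T$ preserves $\OO(h^n)$ for $n\ge0$,
and $\int_0^\sigma$ preserves it for $n\le0$.

Let $\hat\Theta=\Theta+Xh$. At fixed $t$, the gradient of $m/h$ is
$h^{-1}(\nabla m-h^{-1}\partial_X(m\nabla\hat\Theta))$. Using this twice gives
$$\frac h\beta\Delta v_i=\Delta m-h^{-1}\partial_X\bigl(2\nabla\hat\Theta\cdot\nabla m+m\Delta\hat\Theta\bigr)
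+h^{-2}\partial_X^2\bigl(|\nabla\hat\Theta|^2m\bigr).$$
Consequently,
\begin{multline}\label{profile.equation}
\frac{h^2}\beta\Bigl(\partial_t^2\bigl[F(\hat\psi_0+v_i)-F(\hat\psi_0)\bigr]-\Delta v_i\Bigr)\\
=\partial_X\T m+h\B m+\partial_X^2\Bigl(\Lambda m^2+\frac\beta hS(m)\Bigr).
\end{multline}
Here, $\Lambda=\beta F''(\hat\psi_0)/(2h^2)$ is evaluated on $\Sigma$, the polynomial $S$ has tame
coefficients and is divisible by $m^2$, and
\begin{gather*}
\B m=\partial_X^2(Qm)+h^{-1}\partial_X\bigl(X(2\nabla h\cdot\nabla m+m\Delta h)\bigr)-\Delta m,\\
Q=h^{-2}\bigl(a(\Theta+hX,x)-|\nabla\Theta+X\nabla h|^2\bigr).
\end{gather*}
By \eqref{eikonal} and \eqref{transport}, $Q$ vanishes to second order at $X=0$ and is tame. Taylor's
formula gives an expansion $\B\sim\sum_{j\ge0}h^j\B_j$, to any finite order, with tame coefficients and
remainders. Let $\mathcal M_n$ be the class of profiles whose moments in $X$ of order less than $n$ vanish.
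Since $Q\sim\sum h^jX^{j+2}Q_j(x)$, the operator $\B_j$ maps $\mathcal M_n$ to $\mathcal M_{n-j}$. For $n\ge1$,
the operator $\partial_X^{-1}=\int_0^X$ maps $\mathcal M_n$ to $\mathcal M_{n-1}$ and keeps the support in
$[0,X_0]$.

\subsection{The leading profile}
Let $\gamma=\Lambda b/a$ on $\Sigma$, and let $\Gamma=\int_0^\sigma\gamma$. By \eqref{front.values},
$$\gamma=\kappa e^{-2\kappa(T-\sigma)}\bigl(\gamma_0(\omega\sigma)+o(1)\bigr).$$
Integrating by parts, and using \eqref{ladder} for the second bound, we obtain
\begin{equation}\label{Gamma}
\Gamma=\frac{\bar\gamma}2e^{-2\kappa(T-\sigma)}+o(1),\qquad
\Gamma(T,\xi)-\Gamma(\sigma,\xi)\ge\frac{\bar\gamma}4\bigl(1-e^{-2\kappa(T-\sigma)}\bigr).
\end{equation}

Choose a tame $\zeta\in\mathcal M_{2L+1}$, supported in $[0,X_0]$, with $|\zeta'|\le1-\lambda$, which is
nondecreasing on $[0,3]$ and equals $1$ on $[1+3\lambda,3]$.\footnote{Mollify a ramp of slope
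$1/(1+2\lambda)$ at the scale $\lambda/2$, and return gently to zero. The moments can be cancelled by bumps
of size $O(1/X_0)$ on $[X_0/2,X_0]$.} Let $0\le\chi\le1$ be a smooth cutoff to the unit disc that equals $1$
on the disc of radius $1/2$, and set
$$\varphi(\xi,X)=-\chi(\xi/\rho)\zeta(X)/\Gamma(T,\xi).$$
Burgers' equation $\T m_0+\partial_X(\Lambda m_0^2)=0$ is solved by
\begin{equation}\label{m0}
m_0(\sigma,\xi,X)=b\,\varphi(\xi,X'),\qquad X=X'+\Gamma(\sigma,\xi)\varphi(\xi,X').
\end{equation}
By \eqref{Gamma}, the Jacobian $\mathcal J=\partial X/\partial X'$ satisfies
\begin{equation}\label{Jacobian}
\mathcal J\ge\tfrac14\bigl(\lambda+1-e^{-2\kappa(T-\sigma)}\bigr).
\end{equation}
Thus, $m_0=\OO(1)$, and $m_0$ has mean zero in $X$. Since $\Gamma$ is $\beta/h^2$ times a tame function, we
have $m_0-b\varphi=\OO(\beta/h^2)$. When $T-\sigma=O(h_*)$, the ramp has nearly collapsed, and \eqref{m0}
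gives
\begin{equation}\label{steep}
\begin{gathered}
m_0\le0\quad\text{and}\quad\partial_Xm_0\le0\qquad\text{for }X\le1,\\
-m_0\approx1\qquad\text{for }4\lambda\le X\le1,\ |\xi|\le\rho/2.
\end{gathered}
\end{equation}

\subsection{The correctors}
Below, $\partial_t^{-1}$ denotes $\int_0^t$.

\begin{proposition}\label{prop.pulse}
There is a profile $m=m_0+\OO(h)$, continuous on $\Sigma$, such that $\psi_1=\psi_0+v$ and
$R=\partial_t^2F(\psi_1)-\Delta\psi_1$ satisfy, for $0\le t\le T$,
\begin{gather}
|\partial^nv|\lessapprox h_*^2H^{-1-n},\qquad n\ge0,\label{v.bound}\\
\int_0^T\|\partial_t(F'(\psi_1)-a)\|_\infty\,dt\le C\log k,\label{log.bound}\\
\|\partial^nR\|_2\lessapprox h_*^4H^{-3-n},\qquad0\le n\le2,\label{R.fixed}\\
\int_{\max(0,t-1)}^t\|\partial_t^{j-1}R\|_2\,dt'\lessapprox h_*^4H(t)^{-1-j},\qquad0\le j\le3.\label{R.bound}
\end{gather}
The constant in \eqref{log.bound} is independent of $K$ and $M$.
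\end{proposition}

\pf{Proposition \ref{prop.pulse}}
We begin with the linear part of \eqref{profile.equation}. Let $\phi_0=b\varphi$. For $1\le n\le2L$, solve
$$\T\phi_n=-\partial_X^{-1}\sum_{j<n}h^{j+1}\B_j\phi_{n-1-j},\qquad\phi_n|_{\sigma=T}=0.$$
By induction, $\phi_n=\OO(h^n)$ and $\phi_n\in\mathcal M_{2L+1-n}$. Hence, $\phi=\sum\phi_n$ has mean zero, and
\begin{equation}\label{linear.residual}
(\partial_X\T+h\B)\phi=\OO(h^{2L+1})=\OO(\beta h).
\end{equation}

Now let $m=m_0+(\phi-\phi_0)+m_1$. If $m_1=\OO(\beta/h)$, then also $m_1=\OO(h)$, and the right side of
\eqref{profile.equation} is
$$\partial_X\bigl[\T m_1+2\partial_X(\Lambda m_0m_1)+E\bigr]+\OO(\beta),$$
where
$$E=h\,\partial_X^{-1}\B(m_0-\phi_0)+\partial_X\Bigl(2\Lambda m_0\phi_1+\frac\beta hS(m_0)\Bigr)=\OO(\beta/h).$$
We used here that $m_0-\phi_0$ has mean zero. In the variables $(\sigma,\xi,X')$, the bracket vanishes if
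$$\partial_\sigma(\mathcal Jm_1/b)=-\mathcal JE/(2ab).$$
We integrate this from $\sigma=0$ and find that indeed $m_1=\OO(\beta/h)$.

The bound \eqref{v.bound} follows from \eqref{ansatz}. Next, \eqref{scales} and \eqref{Jacobian} give
$$|\partial_t(F'(\psi_1)-a)|\le C\eps^{q-1}|\partial_tv|+k|v|
\le\frac{C\kappa e^{-2\kappa(T-t)}}{\lambda+1-e^{-2\kappa(T-t)}}+k^Ch_*.$$
The integral of the right side is at most $C\log(1/\lambda)$, which proves \eqref{log.bound}.

The residual has three parts. The first is \eqref{R0}, which is negligible if $M$ is large. The second is
the sum of the residuals of the separate sheets, and each of these is $\OO(\beta^2/h^2)$. Their derivatives
of order $n$ are $\lessapprox h_*^4H^{-2-n}$. Each sheet passes a given point in time $O(h)$, and there are
$\lessapprox1$ sheets, so the integral of this part over $[0,t]$ is $\lessapprox h_*^4H(t)^{-1}$.

The third part is $\partial_t^2I$, where
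$$I=F(\psi_0+v'+v'')-F(\psi_0+v')-F(\psi_0+v'')+F(\psi_0)$$
and $v',v''$ are an incident pulse and its reflection. These overlap only within $O(H)$ of a mirror, and
there $|\psi_0|\lesssim H$ by the boundary condition. Each monomial of $I$ has degree $p\ge3$ and contains
$v'v''$. Thus, $|\partial^nI|\lessapprox h_*^4H^{-1-n}$. In a unit time interval, the support of $I$ has
space-time measure $O(H^2)$, so the Schwarz inequality gains a factor of $H$ in $L^1_tL^2_x$. This proves
\eqref{R.fixed} and \eqref{R.bound}.\qed

\subsection{The data}

\begin{lemma}\label{lemma.data}
There are smooth compatible data, supported in the part of the gap over $D'$, with
\begin{equation}\label{data.size}
\|f\|_{H^N}+\|g\|_{H^{N-1}}\le k^{N-J},\qquad1\le N\le J,
\end{equation}
for which the solution of \eqref{psi.equation} satisfies
\begin{equation}\label{data.error}
\sum_{n\le3}\|\partial^n(\psi-\psi_1)(0,\cd)\|_2\lessapprox h_*^4h_0^{-6}.
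\end{equation}
\end{lemma}

\pf{Lemma \ref{lemma.data}}
Near $t=0$, the pulse lies over $\Sigma_0$ and away from the mirrors. Let $u_1=\beta\,\partial_X^{-1}\phi$, so
that $\partial_tu_1=\beta\phi/h$, and take $f=u_1(0,\cd)$. Integrating \eqref{linear.residual} in $t$ shows
that $\partial_t(a\partial_tu_1)-\Delta u_1=\OO(\beta^2)$. Moreover, $v-\partial_tu_1=\OO(\beta^2/h^3)$ and
$\partial_t\psi_0(0,\cd)=0$. Therefore,
\begin{equation}\label{data.match}
\partial_tF(\psi_1)(0,\cd)-\Delta f=\OO(\beta^2/h^4).
\end{equation}

We take $g=\psi_1(0,\cd)+g'$, where $g'$ restores compatibility. Near the boundary $f=0$, so the formal
solution $\psi$ is even in $t$ there. The remaining conditions are $\partial_t^{2j}\psi(0,\cd)|_\bdy=0$. The
$j$th of these expresses the normal derivative of $g$ of order $2j$ in terms of derivatives of lower normal
order. By \eqref{R0}, the function $\psi_0(0,\cd)$ satisfies any fixed number of them up to $O(k^{C-M})$, in
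any fixed $C^n$ norm. We correct the normal derivatives one after another and apply Borel's lemma. For
large $M$, this gives $\|g'\|_{C^J}\le h_*^5$.

Now \eqref{data.size} follows from \eqref{psi0} and \eqref{v.bound}, since $h_*\approx h_0^L$. The bound
\eqref{data.error} follows from \eqref{data.match}, the equation, and \eqref{R.fixed}.\qed

\bigskip
\section{Energy estimates}\label{energy}

We shall use the standard local theory; see \cite{KSS1}. For smooth, compatible data of bounded support,
\eqref{psi.equation} has a unique smooth solution on an interval whose length is bounded below in terms of
a fixed Sobolev norm of the data. Set
$$\|e\|_{(j)}=\sum_{n\le j}\|\partial^ne(t,\cd)\|_2.$$
The solution continues for as long as $\|\psi\|_{(3)}$ remains bounded.\footnote{After commuting with
$\partial_t$ and using elliptic regularity and Sobolev's lemma, the energy inequality at each higher order is
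linear in the top norm.}

We must allow the error to grow exponentially, since the pulse itself does. Let
\begin{equation}\label{weights}
w_j(t)=h_*^{3.999}H(t)^{-\nu_j},\qquad(\nu_0,\nu_1,\nu_2,\nu_3)=(1.33,\ 2.33,\ 3.33,\ 4.65).
\end{equation}
The properties of these weights that matter are
\begin{equation}\label{weight.facts}
w_{j-1}\le Hw_j,\qquad(w_2w_3)^{1/2}\le h_*^{0.009},\qquad(w_1w_2)^{1/2}\le h_*^{1.169},
\end{equation}
for $t\le T$, and
\begin{equation}\label{rates}
\nu_0>1.325,\qquad\nu_j>1.325\,(j+\tfrac12),\quad j=1,2,3.
\end{equation}

\begin{proposition}\label{prop.energy}
For the data of Lemma \ref{lemma.data}, the solution $\psi$ exists on $[0,T]$, and $e=\psi-\psi_1$ satisfies
\begin{equation}\label{e.bound}
\|e\|_{(j)}\lessapprox w_j,\qquad0\le j\le3.
\end{equation}
Moreover, the solution $\tilde\psi$ of \eqref{psi.equation} that has the Cauchy data of $\psi-v$ at $t=T$
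exists on $[T,T+1]$, and there
\begin{equation}\label{tilde.bound}
|\tilde\psi-\psi_0|\le h_*^{1.1},\qquad|\partial\tilde\psi|\le1.
\end{equation}
\end{proposition}

\pf{Proposition \ref{prop.energy}}
By \eqref{data.error}, the bound \eqref{e.bound} holds at $t=0$. We assume that
\begin{equation}\label{bootstrap}
\|e\|_{(j)}\le h_*^{-0.003}w_j,\qquad0\le j\le3,
\end{equation}
on some interval, and we prove \eqref{e.bound} there by induction on $j$. For large $K$, this improves
\eqref{bootstrap} and closes the continuity argument. Agmon's inequality
$\|\cdot\|_\infty^2\lesssim\|\cdot\|_{H^1}\|\cdot\|_{H^2}$ and \eqref{weight.facts} give
\begin{equation}\label{e.pointwise}
|e|\lesssim h_*^{1.166},\qquad|\partial e|\lesssim h_*^{0.006}.
\end{equation}

\medskip\noindent{\em The commuted equations.}
Let $\A=F'(\psi)\ge1$. For $0\le j\le3$, the function $e_j=\partial_t^{j-1}e$ vanishes on $\bdy$. We define $f_j$
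and $E_j$ by
\begin{equation}\label{commuted}
\A\,\partial_t^2e_j+(j+1)a_t\partial_te_j-\Delta e_j=f_j,\qquad
E_j=\frac12\int\A(\partial_te_j)^2+|\nabla e_j|^2\,dx.
\end{equation}
Let $\mathcal D(t)=\|\partial_t(\A-a)\|_\infty+\|\partial_t(F'(\psi_1)-a)\|_\infty$. By \eqref{log.bound} and
\eqref{e.pointwise}, we have $\int\mathcal D\,dt\le C\log k$. Also, $\mathcal D\lessapprox1$. We claim that if
\eqref{e.bound} is known below order $j$, then
\begin{equation}\label{f.bound}
\|f_j\|_2\le C\mathcal DE_j^{1/2}+k^Cw_j+\|\partial_t^{j-1}R\|_2.
\end{equation}

To see this, apply $\partial_t^{j+1}$ to
$$F(\psi)-F(\psi_1)=F'(\psi_1)e+\sum_{i\ge2}\binom pi\psi_1^{p-i}e^i.$$
The terms that contain $\partial_t^{j+1}e$ add up to $\A\,\partial_t^2e_j$. The linear term with $\partial_t^je$
gives the second term of \eqref{commuted} and the first term of \eqref{f.bound}. By \eqref{v.bound}, the
other linear terms are $\lessapprox H^{l-j}\|e\|_{(l)}\lessapprox w_j$ in $L^2$, where $l<j$.

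The remaining terms are $\lessapprox H^{-n}\prod_i|\partial_t^{l_i}e|$, with at least two factors, $l_i\le j$,
and $n+\sum l_i=j+1$. We place the highest factor in $L^2$ and use \eqref{e.pointwise}, in the form
$|\partial_t^le|\lesssim h_*^{0.006}H^{1-l}$, for the others. The result is $\lessapprox h_*^{0.003}w_j$. The only
term not covered is $(\partial_t^2e)^2$ when $j=3$, and for it
$$\|\partial_t^2e\|_4^2\lesssim\|e\|_{(2)}^{1/2}\|e\|_{(3)}^{3/2}\le h_*^{0.003}w_3.$$
When $j=0$, there is also the constant of integration $\partial_t[F(\psi)-F(\psi_1)](0,\cd)$, which is
controlled by \eqref{data.error}. This proves \eqref{f.bound}.

\medskip\noindent{\em The growth rate.}
The energy identity for \eqref{commuted} gives
\begin{equation}\label{energy.identity}
\partial_tE_j\le-\bigl(j+\tfrac12\bigr)\int a_t(\partial_te_j)^2\,dx+C\mathcal DE_j+C\|f_j\|_2E_j^{1/2}.
\end{equation}
By \eqref{psi0} and the bound $A\le1$,
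$$-a_t\le pk\eps^q\bigl((-\partial_\tau\cos^q\tau)_++o(1)\bigr).$$
The mean of $(-\partial_\tau\cos^q\tau)_+$ is $1/\pi$, and $1/G_*<1.325$ by Lemma \ref{lemma.G}. In view of
\eqref{kappa}, there is a fixed smooth, positive, periodic function $B$ of mean $1.325$ with
\begin{equation}\label{B}
-a_t\le2\kappa B(\omega t).
\end{equation}
For $j=0$, the first term on the right of \eqref{energy.identity} is then at most $2\kappa BE_0$. Gronwall's
inequality, \eqref{f.bound}, \eqref{R.bound}, and \eqref{rates} give $E_0^{1/2}\lessapprox w_0$.

For $j\ge1$, we need to save a factor of two, and we do so by equipartition of energy. By the inductive
hypothesis and \eqref{weight.facts}, we have $\|e_j\|_2\le w_j$. Let $I_j=\int\A e_j\partial_te_j\,dx$.
Multiplying \eqref{commuted} by $e_j$ shows that
$$\int\A(\partial_te_j)^2\,dx=E_j+\tfrac12\partial_tI_j+O\bigl(w_j(k^CE_j^{1/2}+\|f_j\|_2)\bigr).$$
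Accordingly, we set
$$\tilde E_j=E_j-\bigl(j+\tfrac12\bigr)\kappa B(\omega t)I_j+w_j^2=(1+o(1))(E_j+w_j^2).$$
From \eqref{f.bound}, \eqref{energy.identity}, and \eqref{B}, it follows that
$$\partial_t\tilde E_j^{1/2}\le\Bigl(\bigl(j+\tfrac12+o(1)\bigr)\kappa B(\omega t)+C\mathcal D\Bigr)\tilde E_j^{1/2}
+k^Cw_j+C\|\partial_t^{j-1}R\|_2.$$
By \eqref{rates}, the integrating factor from $t'$ to $t$ is $\lessapprox w_j(t)/w_j(t')$. Since
$T\lessapprox1$, \eqref{R.bound} then yields $E_j^{1/2}\lessapprox w_j$.

This is \eqref{e.bound} if $j\le1$. For $j=2,3$, we solve
$\Delta e=\partial_t^2[F(\psi)-F(\psi_1)]+R$ for the missing derivatives. The bound for $E_j$,
\eqref{R.fixed}, and the product estimates above give $\|\partial^{j-2}\Delta e\|_2\lessapprox w_j$. Elliptic
regularity for $e$ and $\partial_te$ completes the induction.

\medskip\noindent{\em The solution without the pulse.}
The data for $\tilde\psi$ are compatible, as $v$ vanishes near the mirrors when $t$ is near $T$. The function
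$\tilde e=\tilde\psi-\psi_0$ has the same Cauchy data as $e$, so by the equation it satisfies \eqref{e.bound}
at $t=T$. We repeat the argument on $[T,T+1]$ with $\psi_0$ in place of $\psi_1$ and with
$\tilde e_0=e_0(T,\cd)+\int_T^t\tilde e$. The constant of integration at order zero changes by
$O(|v||\partial_te|+k^C|e|)$, which is $\lessapprox w_0$ in $L^2$. Thus, \eqref{e.pointwise} holds for $\tilde e$,
and \eqref{tilde.bound} follows.\qed

\bigskip
\section{Proof of blow up}\label{blowup}

We now prove Theorem \ref{main.theorem}. The main step is to show that the data of Lemma \ref{lemma.data}
satisfy
\begin{equation}\label{goal}
T_*(f,g)\le T+1\le k^{qJ}.
\end{equation}
Suppose instead that $\psi$ is smooth on $[0,T+1]$. We have no pointwise bound for $\psi$ after time $T$, and
we shall compare it to $\tilde\psi$ using only integral identities.

\subsection{Preliminary results}
We work where $T\le t\le T+\rho$ and $|x-x_*|\le4\rho$. Let $\Theta$ describe the sheet through $(T,x_*)$,
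and set
$$s=t-\Theta(x),\qquad\ell=100\lambda h_*,\qquad V=\psi-\tilde\psi.$$
The sheet is even and $\gamma_0(\omega T)=\bar\gamma>0$. Thus, \eqref{front.values}, \eqref{eikonal}, and
\eqref{tilde.bound} give
\begin{equation}\label{background}
\tilde\psi\approx\eps,\qquad F'(\tilde\psi)-|\nabla\Theta|^2=o(|s|+\ell).
\end{equation}
In particular, $\tilde\psi>0$.

The Cauchy data of $V$ at $t=T$ are those of $v$, and they are supported where $|x-x_*|\le2\rho$ and
$0\le s\lesssim h_*$. Since both solutions are smooth, $V$ solves a linear equation with principal part
$F'(\tilde\psi)\partial_t^2-\Delta$ and bounded coefficients. The speed for this operator is at most one, and
the surface $s=-\ell(t-T)$ is spacelike by \eqref{background}. Hence,
\begin{equation}\label{support}
V=0\quad\text{unless}\quad|x-x_*|\le3\rho\ \text{ and }\ s\ge-\ell.
\end{equation}

Define
$$\G=F(\psi)-F(\tilde\psi),\qquad\N=\G-F'(\tilde\psi)V,\qquad\E=\int_0^V\eta F'(\tilde\psi+\eta)\,d\eta.$$
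Then $\partial_t^2\G=\Delta V$, $\E\approx V^2+V^{p+1}$, and $|\N|\lesssim\E$. We also need a potential for $V$,
and we take
$$\mathcal U=\beta\,\partial_X^{-1}m_0\big|_{t=T}+\int_T^tV\,dt'.$$
Since $m_0$ has mean zero, $\mathcal U$ also satisfies \eqref{support}. The function
$g_1=\partial_t\G-\Delta\mathcal U$ is independent of $t$. At $t=T$, both of its terms equal
$\beta h^{-2}|\nabla\Theta|^2\partial_Xm_0+O(k^Ch_*)$ and are supported in a layer of width $O(h_*)$. Thus,
$\|g_1\|_2^2\lessapprox h_*^3$. A direct computation gives
\begin{equation}\label{relative.energy}
\partial_t\bigl(\E+\tfrac12|\nabla\mathcal U|^2\bigr)-\nabla\cdot(V\nabla\mathcal U)=g_1V-\partial_t\tilde\psi\,\N.
\end{equation}
By Gronwall's inequality, it follows that
\begin{equation}\label{apriori}
\int\E+|\nabla\mathcal U|^2\,dx\lessapprox h_*^3,\qquad T\le t\le T+\rho.
\end{equation}

\subsection{Proof of \eqref{goal}}
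Let $\vartheta(t)=(1-(t-T)/\rho)_+^4$ and $\Phi(S)=(1-S)_+^4$. The function $\Phi$ and its derivatives will be
evaluated at $S=s/\ell$, and double integrals are taken over $t\ge T$. For $S\ge-1$,
\begin{equation}\label{test.facts}
\Phi+|\Phi'|+\Phi''\lesssim(\Phi'')^{1/2},\qquad\vartheta+\rho|\vartheta'|+\rho^2|\vartheta''|\lesssim\vartheta^{1/2}.
\end{equation}

First, we multiply \eqref{relative.energy} by $\vartheta\Phi'/\tilde\psi$ and integrate by parts. By
\eqref{apriori}, every term is $O(k^Ch_*^3)$ except for those in which a derivative falls on $\Phi'$. Hence,
$$\iint\frac{\vartheta\Phi''}{\ell\tilde\psi}
\Bigl(\E-\tfrac12|\nabla\Theta|^2V^2+\tfrac12|\nabla\mathcal U+V\nabla\Theta|^2\Bigr)\le k^Ch_*^3.$$
We drop the square and use \eqref{background} and \eqref{apriori}. With
$\mathcal C=\E-\frac12F'(\tilde\psi)V^2$, this gives
\begin{equation}\label{first.identity}
\iint\frac{\vartheta\Phi''}\ell\,\frac{\mathcal C}{2\tilde\psi}\le k^Ch_*^3.
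\end{equation}

Second, we test $\partial_t^2\G=\Delta V$ against $\Xi=\ell\vartheta\Phi$ to get
\begin{equation}\label{mass}
\iint\N\,\partial_t^2\Xi+V\bigl(F'(\tilde\psi)\partial_t^2\Xi-\Delta\Xi\bigr)
=\int_{t=T}\bigl(\Xi\,\partial_t\G-\G\,\partial_t\Xi\bigr)\,dx.
\end{equation}
At $t=T$, we have
$$\G=(1+o(1))\frac\beta hm_0+O(k^Ch_*^2),\qquad\partial_t\G=(1+o(1))\frac\beta{h^2}\partial_Xm_0+O(k^Ch_*).$$
By \eqref{steep}, both leading terms are nonpositive for $s\le\ell$. Moreover, $-m_0\approx1$ when
$\ell/4\le s\le\ell/2$ and $|\xi|\le\rho/2$. The right side of \eqref{mass} is therefore at most
$-c\beta h_*^{-1}\ell\rho^2+k^Ch_*^3$, where $c>0$. On the left, \eqref{background}, \eqref{test.facts}, and
the bound $|\Delta\Theta|\le1/\rho$ show that
$$|F'(\tilde\psi)\partial_t^2\Xi-\Delta\Xi|\lesssim\rho^{-1}(\vartheta\Phi'')^{1/2}$$
on the support of $V$. The terms in $\N\partial_t^2\Xi$ that contain a derivative of $\vartheta$ are handled by
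\eqref{apriori}. Adding \eqref{first.identity}, we arrive at
\begin{equation}\label{combined}
\iint\frac{\vartheta\Phi''}\ell\Bigl(\N+\frac{\mathcal C}{2\tilde\psi}\Bigr)+c\frac\beta{h_*}\ell\rho^2
\le\frac C\rho\iint(\vartheta\Phi'')^{1/2}|V|+k^Ch_*^3.
\end{equation}

Neither $\N$ nor $\mathcal C$ has a sign, but this combination is coercive for all real $V$. Indeed, since
$q$ is even, $F'(\tilde\psi+\eta)-F'(\tilde\psi)$ equals $\eta(\eta+2\tilde\psi)$ times a factor which is at least
$p\tilde\psi^{q-2}$. Thus,
\begin{align*}
2\tilde\psi\N+\mathcal C&=\int_0^V(\eta+2\tilde\psi)\bigl(F'(\tilde\psi+\eta)-F'(\tilde\psi)\bigr)\,d\eta\\
&\ge p\tilde\psi^{q-2}V^2\bigl(2\tilde\psi^2+\tfrac43\tilde\psi V+\tfrac14V^2\bigr)\ge\tfrac{2p}9\tilde\psi^qV^2.
\end{align*}
The first term in \eqref{combined} is consequently $\gtrsim\eps^{q-1}\ell^{-1}\iint\vartheta\Phi''V^2$. By
\eqref{support}, the integrals are over a set of measure $O(\ell\rho^3)$. The Schwarz inequality now gives
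$$\frac\beta{h_*}\ell\rho^2\lesssim\eps^{1-q}\ell^2\rho+k^Ch_*^3.$$
By \eqref{scales}, this says that $\kappa\rho\lesssim\kappa\rho^2+k^Ch_*$. For large $K$ and $k$, this is false,
and \eqref{goal} is proved.

\subsection{The obstacle}
Let $J_0\ge10$ and $0<c\le c_0/2$. Enumerate the pairs $(p,J)$ with $p\ge3$ odd and $J\ge p+J_0$ as
$(p_n,J_n)$, $n\ge1$, and note that $J_n\to\infty$. Choose disjoint open discs $D_n\subset D_0$. Carry out
the construction for $(p_n,J_n,D_n)$, with $k_n$ so large that \eqref{goal} holds and
$k_n^{-1/2}\le2^{-n}c$. If $d_n$ is the resulting mirror, then
$$d=\pi+\sum_n(d_n-\pi)$$
is smooth, and $\|d-\pi\|_{C^{J_0}}\le c$. We take $\K=\K_d$. Since $J_0$ and $c$ are arbitrary, this obstacle
may be placed in any $C^\infty$ neighborhood of $\K_0$.

The $n$th construction depends on $d$ only over $D_n$, apart from the uniform Sobolev and elliptic
constants. Thus, \eqref{data.size} and \eqref{goal} hold outside of $\K$ for every $n$. Fix $p$, and pass to
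the subsequence on which $p_n=p$. By \eqref{data.size}, the data tend to zero in every Sobolev space, and for
$J_n>N$,
$$T_*(f_n,g_n)\le k_n^{qJ_n}\le\bigl(\|f_n\|_{H^N}+\|g_n\|_{H^{N-1}}\bigr)^{-qJ_n/(J_n-N)}.$$
This gives \eqref{lifespan}, and Theorem \ref{main.theorem} follows.\qed

\bigskip
\end{document}
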